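\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Stable singularities]{Stable singularities of fully nonlinear uniformly elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We show that generic regularity fails for fully nonlinear uniformly elliptic equations. In every dimension $n\geq 5$ we construct an equation $F(D^2u)=0$ with a singular solution that stays singular under all small perturbations of the boundary data and of the operator. It follows that Isaacs equations with finitely many controls can have solutions which are not $C^{1,1/2}$, and that viscosity solutions cannot always be approximated by classical solutions of nearby equations. For large ellipticity ratio, the operators whose solutions are all classical form a nowhere dense set.
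\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of viscosity solutions of the uniformly elliptic equation
\begin{equation}\label{eq: main}
F(D^2u)=0 \qquad \text{in } B_1\subset\R^n .
\end{equation}
We prove that they can be stable, in the sense that no small change of $F$ or of the boundary values removes them.

Solutions of \eqref{eq: main} are $C^{2,\alpha}$ if $n=2$, by Nirenberg \cite{N}, and if $F$ is convex or concave, by Evans \cite{E} and Krylov \cite{Kr1}. Several nonconvex classes are also understood. Cabr\'e--Caffarelli \cite{CaC} treated the minimum of a convex and a concave operator. Estimates for $D^2u$ in $C^\alpha$ in terms of its supremum were obtained by Caffarelli--Yuan \cite{CY} under a partial convexity condition on $\{F=0\}$, by Yuan \cite{Y} for the special Lagrangian equation in $\R^3$, by Streets--Warren \cite{SW} for the twisted Monge--Amp\`ere equation, and by Collins \cite{Co} for equations of twisted type. The general problem, emphasized in \cite{Co}, is to decide how far the Evans--Krylov theory extends beyond convexity.

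Nadirashvili--Vl\u adu\c t \cite{NV1} found the first nonclassical solution, in $\R^{12}$. Examples in $\R^5$ were given by Nadirashvili--Tkachev--Vl\u adu\c t \cite{NTV} and, with unbounded Hessian, in \cite{NV2}. Recently Chu constructed further families \cite{Chu2} and solutions with large singular sets \cite{Chu1}. Bhattacharya--Orriols--Skorobogatova \cite{BOS} found a singular $C^{1,1}$ solution of the special Lagrangian equation in $\R^5$, which Dimler--Gaia \cite{DG} deformed into infinite families. In these constructions the boundary data, and usually the operator, are chosen together with the solution. They therefore leave open the possibility that singularities are exceptional. This is what happens for area minimizing hypersurfaces in $\R^8$ \cite{HS}, and for the obstacle problem in low dimensions \cite{FRS}, where generic data give smooth solutions. We show that it does not happen for \eqref{eq: main}.

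Let $S^{n\times n}$ denote the symmetric matrices, with the norm $|M|^2=\Tr M^2$.

\begin{defn}
An operator $F:S^{n\times n}\to\R$ is {\em $(\lambda,\Lambda)$-elliptic} if
\[
\lambda\Tr P\leq F(M+P)-F(M)\leq\Lambda\Tr P\qquad\text{for all } P\geq0,
\]
and {\em uniformly elliptic} if this holds for some $0<\lambda\leq\Lambda$. It is a {\em Hessian operator} if $F(O^TMO)=F(M)$ for all $O\in O(n)$.
\end{defn}

Identify $\R^5$ with the traceless matrices in $S^{3\times3}$. For $n\geq5$ write $z=(x,y)\in\R^5\times\R^{n-5}$, and set
\begin{equation}\label{eq: w}
w_d(z)=\sqrt6\,\frac{\Tr(x^3)}{|x|^{3-d}},\qquad 1<d\leq2 .
\end{equation}
These functions are homogeneous of degree $d$. They are the examples of \cite{NTV,NV2}, and we will use the following fact from those papers.

\begin{thm}[\cite{NTV} for $d=2$, \cite{NV2} for $1<d<2$]\label{thm: NV}
If $n=5$, then $w_d$ solves $F_{NV}(D^2w_d)=0$ in $B_1$ for a uniformly elliptic Hessian operator $F_{NV}$ depending on $d$. For $d=2$ the operator can be taken smooth.
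\end{thm}

Many operators annihilate $w_d$. Our main theorem is that one of them makes the singularity attract all nearby solutions. Equations and inequalities are understood in the viscosity sense throughout.

\begin{thm}\label{thm: main}
{\rm (a)} Let $n\geq5$ and $\frac{10}{7}<d<2$. There is a uniformly elliptic Hessian operator $F$, positively homogeneous of degree one, with the following property. For every $\kappa>0$ there exist $\epsilon,C>0$ such that, if $u\in C(\overline{B_1})$ satisfies
\begin{equation}\label{eq: approx}
|F(D^2u)|\leq\epsilon\,(1+|D^2u|)\quad\text{in }B_1
\end{equation}
and $|u-w_d|\leq\epsilon$ on $\del B_1$, then there is a point $z_*\in B_{1/4}$ with
\begin{equation}\label{eq: concl a}
C^{-1}r^{d+\kappa}\leq\inf_{\ell\ {\rm affine}}\|u-\ell\|_{L^\infty(B_r(z_*))}\leq Cr^{d-\kappa},\qquad 0<r\leq\tfrac12 .
\end{equation}

{\rm (b)} Let $n=5$ and $d=2$. There is a smooth, uniformly elliptic Hessian operator $F$ with the following property. For all $0<\lambda'\leq\Lambda'$ there exist $\epsilon,C>0$ such that, if $\widetilde F(M,z)$ is continuous, $(\lambda',\Lambda')$-elliptic in $M$, and
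\begin{equation}\label{eq: close}
|\widetilde F(M,z)-F(M)|\leq\epsilon\qquad\text{for }|M|\leq\epsilon^{-1},\ z\in B_1,
\end{equation}
then every solution $u\in C(\overline{B_1})$ of $\widetilde F(D^2u,z)=0$ with $|u-w_2|\leq\epsilon$ on $\del B_1$ has a point $z_*\in B_{1/4}$ with
\begin{equation}\label{eq: concl b}
\inf_{\deg P\leq2}\|u-P\|_{L^\infty(B_r(z_*))}\geq C^{-1}r^2,\qquad 0<r\leq\tfrac12 .
\end{equation}
Suppose in addition that $\widetilde F$ is independent of $z$, that it is $C^2$ with $|D^2\widetilde F|\leq K_0$ on $\{|M|\leq20\}$, and that $\epsilon$ is small depending also on $K_0$. Then $u\in C^{1,1}(B_{1/2}(z_*))$, and $z_*$ is the only point of this ball where $u$ is not $C^2$.
\end{thm}

No symmetry is required of the perturbations, and they need only be small in the uniform norm. To our knowledge these are the first singular solutions of \eqref{eq: main} shown to be stable. The last assertion says that the step from $C^{1,1}$ to $C^2$, which is the one at stake in \cite{CY,Y,SW,Co}, fails on an open set of smooth equations and boundary data. We illustrate the theorem with three examples.

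\begin{ex}[Analytic equations]
Take $F$ and $\epsilon$ from part (a), with $d=1.45$ and $\kappa=0.01$. Convolving $F$ with a narrow Gaussian gives a real analytic, uniformly elliptic Hessian operator $\widetilde F$ with $|\widetilde F-F|\leq\epsilon/2$. Let $g$ be any continuous function with $|g-w_d|\leq\epsilon/2$ on $\del B_1$, for instance a polynomial. Then the solution of $\widetilde F(D^2u)=0$ with boundary values $g$ is not $C^{1,1/2}$ in the interior. So the boundary data admitting a classical solution are not dense. There are not even approximate classical solutions, since every $v\in C^2(B_1)\cap C(\overline{B_1})$ must satisfy
\[
\sup_{B_1}|\widetilde F(D^2v)|+\sup_{\del B_1}|v-g|\geq\epsilon/2 .
\]
\end{ex}

\begin{ex}[Elliptic regularization]
Krylov \cite{Kr2} showed that a uniformly elliptic operator can be modified at large matrices so that the solutions become $C^{1,1}$ in the interior and converge to the original ones. Caffarelli--Silvestre \cite{CS} obtained classical approximate solutions by using integro-differential operators. By part (b), no local scheme with fixed ellipticity constants can give $C^2$ solutions. Indeed, if $F_j\to F$ locally uniformly and the $F_j$ are $(\lambda',\Lambda')$-elliptic, then the solution of $F_j(D^2u_j)=0$ with boundary values $w_2$ is nonclassical for all large $j$.
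\end{ex}

\begin{ex}[Finitely many controls]
By \cite{CaC}, solutions of the Isaacs equation $\min\{L_1u,\max\{L_2u,L_3u\}\}=0$ with constant coefficients are $C^{2,\alpha}$. Part (a) implies that this does not extend to all finite min-max combinations of linear operators. See Theorem~\ref{thm: isaacs} below.
\end{ex}

The proof of Theorem~\ref{thm: main} rests on the freedom to prescribe the linearization $L$ of $F$ along $w_d$. The symmetries of the equation always give solutions of $Lv=0$ that are homogeneous of degree at most $d$. These only move, rotate or rescale the singularity. Any other such solution could destroy it. We choose $L$ to have very little diffusion transverse to the orbits of $SO(3)$ in $\R^5$. Its spectrum then localizes on the single orbit $\{\det x=0,\ |x|=1\}$, where it can be computed, and we find that there are no other solutions of low degree. This is Lemma~\ref{lem: key}. The condition is analogous to Joyce's stability of special Lagrangian cones \cite{J}. The passage from it to the nonlinear statement follows the iteration schemes of Allard--Almgren \cite{AA} and Caffarelli \cite{Caf}. The proof occupies Section~2. In Section~3 we treat Isaacs equations, and prove that $C^2$ regularity fails for an open and dense set of operators.

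\section{Proof of Theorem~\ref{thm: main}}

We treat (a) and (b) together. Thus $\frac{10}7<d\leq2$, with $n=5$ if $d=2$, and we write $w=w_d$. We denote by $\cM^\pm$ the Pucci operators, and by $S(\lambda,\Lambda)$ the class of continuous functions with $\cM^-_{\lambda,\Lambda}(D^2v)\leq0\leq\cM^+_{\lambda,\Lambda}(D^2v)$. We use the standard theory in \cite[Chapters 2, 4, 5]{CC}: stability of viscosity solutions, the interior H\"older estimate and the global modulus of continuity, uniqueness for the Dirichlet problem, and the fact that the difference of two solutions of a $(\lambda,\Lambda)$-elliptic equation \eqref{eq: main} lies in $S(\lambda,\Lambda)$.

We start by computing $D^2w$. Let $G=SO(3)$, let $H\subset G$ be the subgroup of diagonal matrices, and let $Z\subset\R^n$ be the closed, nowhere dense set where $x$ has a repeated eigenvalue. Off $Z$ we can write uniquely
\[
x=\sqrt{\tfrac23}\;r\;g\,{\rm diag}(\cos\theta_0,\cos\theta_1,\cos\theta_2)\,g^{-1},\qquad\theta_k=\theta+\tfrac{2\pi k}3,
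\]
with $r=|x|$, $\theta\in(0,\pi/3)$ and $g\in G/H$. In these coordinates $w=r^d\cos3\theta$.

Let $X_k$ be the left invariant vector field on $G$ generating rotation about the $k$-th axis, and let $e_k$ be the corresponding unit vector in $\R^5$. Then $e_0,e_1,e_2,e_r,e_\theta$ is an orthonormal frame. Under the flow of $X_k$ the point $x$ moves with speed $2r|\sin\theta_k|$ on a circle with curvature vector $-\nabla\log|r\sin\theta_k|$. Hence
\begin{equation}\label{eq: hess}
r^2D^2v(e_k,e_k)=\frac{X_k^2v}{4\sin^2\theta_k}+rv_r+\cot\theta_k\,v_\theta .
\end{equation}
Since $w$ is invariant under the stabilizer $gHg^{-1}$ of $x$, each $e_k$ is an eigenvector of $D^2w$. Using $\sin3\theta\cot\theta_k=\cos3\theta+2\cos\theta_k$, the corresponding eigenvalue of $r^{2-d}D^2w$ is
\[
\mu_k(\theta)=(d-3)\cos3\theta-6\cos\theta_k .
\]
On the span of $e_r,e_\theta$ the matrix of $r^{2-d}D^2w$ is
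\[
\begin{pmatrix}d(d-1)\cos3\theta&-3(d-1)\sin3\theta\\-3(d-1)\sin3\theta&(d-9)\cos3\theta\end{pmatrix}.
\]
Its eigenvalues $\nu_-(\theta)<\nu_+(\theta)$ satisfy $\nu_++\nu_-=(d^2-9)\cos3\theta$. The remaining $n-5$ eigenvalues of $D^2w$ are zero.

Let $I\subset(0,\pi/3)$ be the set where two of the five functions $\mu_k,\nu_\pm$ coincide, or one of them vanishes. These functions are analytic, none is identically zero, and at $\theta=\pi/6$ they take the distinct values $\pm3\sqrt3,\,0,\,\pm3(d-1)$. So $I$ has no accumulation point in $(0,\pi/3)$. For $s>0$ put
\[
\Omega_s=\big\{z\notin Z:\ {\rm dist}\big(\theta,\ I\cup\{0,\pi/3\}\big)>s\big\}.
\]

We now define the linear operator. For small $\delta>0$ set
\[
m=3-d+\frac{\delta(9-d^2)}9,\qquad m'=\begin{cases}m&\text{if }d<2,\\0&\text{if }d=2,\end{cases}
\]
\[
a_k(\theta)=3-m'\cos3\theta\cos\theta_k-3m\sin3\theta\sin\theta_k,
\]
and, off $Z$,
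\begin{equation}\label{eq: L}
Lv=\sum_{k=0}^2a_kD^2v(e_k,e_k)+\delta\big(D^2v(e_r,e_r)+D^2v(e_\theta,e_\theta)\big)+\Delta_yv .
\end{equation}
If $d<2$, then $a_k=3-m(2\cos2\theta_k-\cos4\theta_k)\geq3-\frac32m$. If $d=2$, then $a_k=3-3m\sin^2\theta_k(3-4\sin^2\theta_k)\geq3-\frac{27}{16}m$. So $L$ is uniformly elliptic when $\delta$ is small.

The sums over $k$ of $\cos\theta_k$, $\sin\theta_k$ and $\cos\theta_k\sin\theta_k$ vanish, while those of $\cos^2\theta_k$ and $\sin^2\theta_k$ equal $\frac32$. It follows that $\sum a_k=9$ and
\begin{equation}\label{eq: constraints}
\begin{aligned}
\textstyle\sum_k a_k\,\del_\theta\mu_k+\delta\,\del_\theta(\nu_++\nu_-)&=0,\\
\textstyle\sum_k a_k\mu_k+\delta(\nu_++\nu_-)&=9(m'-m)\cos3\theta .
\end{aligned}
\end{equation}
Moreover $\sum\cot\theta_k=3\cot3\theta$ and $\sum1/\sin\theta_k=3/\sin3\theta$, so that
\[
\textstyle\sum_k a_k\cot\theta_k=b\cot3\theta,\qquad b:=9-3m'>3 .
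\]
By \eqref{eq: hess} the variables therefore separate:
\begin{equation}\label{eq: sep}
\begin{gathered}
r^2(L-\Delta_y)=\delta(r\del_r)^2+9\,r\del_r-\cA,\\
\cA=-\delta\del_\theta^2-b\cot3\theta\,\del_\theta+V(\theta),\qquad V(\theta)=-\sum_k\frac{a_k}{4\sin^2\theta_k}X_k^2 .
\end{gathered}
\end{equation}

Our first lemma realizes $L$ as a linearization, away from the eigenvalue crossings.

\begin{lem}\label{lem: F}
There exist $0<\lambda<\Lambda$, depending only on $n,d,\delta$, such that for each $s>0$ there is a $(\lambda,\Lambda)$-elliptic Hessian operator $F_s$ with the following properties.
\begin{enumerate}
\item[(i)] $F_s(D^2w)=0$ in $\R^n$.
\item[(ii)] For $z\in\Omega_s$, $F_s$ is smooth near $D^2w(z)$, and $DF_s(D^2w(z))$ is the coefficient matrix of $L$ at $z$.
\item[(iii)] $F_s$ is positively homogeneous of degree one if $d<2$, and smooth if $d=2$.
\end{enumerate}
\end{lem}

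\begin{proof}
Let $\cK=\{O^TD^2w(z)O:\ x\neq0,\ O\in O(n)\}$. For $d<2$ this is a cone. We first find a uniformly elliptic Hessian operator $F^0$ which vanishes on $\cK$ and satisfies (iii). If $d=2$ we take $F^0=F_{NV}$.

Suppose $d<2$, and let $\cM^+$ be the Pucci operator with the ellipticity constants $\lambda_0,\Lambda_0$ of $F_{NV}$. Let $N,N'\in\cK$ have ordered eigenvalues $\alpha_i,\alpha_i'$. Both matrices are bounded above by $N'+(N-N')_+$, so $\sum(\alpha_i-\alpha_i')_+\leq\Tr(N-N')_+$. Hence
\[
\cM^+(N-N')\geq\lambda_0\sum(\alpha_i-\alpha_i')+(\Lambda_0-\lambda_0)\sum(\alpha_i-\alpha_i')_+ .
\]
The right side is unchanged if we delete $n-5$ zeros from both lists, because
\[
\sum(\alpha_i-\alpha_i')_+=\int_\R\big(\#\{i:\alpha_i>\tau\}-\#\{i:\alpha_i'>\tau\}\big)_+\,d\tau .
\]
It then equals $\cM^+(D-D')$ for two diagonal $5\times5$ matrices. After multiplication by a common positive constant, both are conjugate to Hessians of $w$ at points of $B_1\subset\R^5$, and so both are zeros of $F_{NV}$. Thus $\cM^+(N-N')\geq0$. Consequently $F^0(M)=\inf_{N\in\cK}\cM^+(M-N)$ has the required properties.

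Next we introduce coordinates near $\cK$. A matrix $N\in\cK$ has eigenvalues $t\mu_k(\theta),t\nu_\pm(\theta),0,\dots,0$, where $t=r^{d-2}$. So
\[
\Tr N=(d-3)(d+6)\,t\cos3\theta,\qquad|N|^2=t^2(c_0+c_1\cos^23\theta),
\]
with $c_0,c_1>0$. For $\theta\in(0,\pi/3)$ we can solve these equations for $t$ and $\theta$, since $p\mapsto p/\sqrt{c_0+c_1p^2}$ has positive derivative. If $d=2$ we put $t=1$ and use only the first equation. This defines smooth $O(n)$-invariant functions $t(M),\theta(M)$ for $M$ near this part of $\cK$. If $d<2$ they are homogeneous of degrees one and zero.

Let $E(M)$ be the distance between the ordered eigenvalue vector of $M$ and that of an element of $\cK$ with parameters $t(M),\theta(M)$. Choose a smooth $\chi_1(\theta)\in[0,1]$, compactly supported in $(0,\pi/3)\setminus I$ and equal to $1$ on $\Omega_s$. For small $\epsilon'>0$ let
\[
U=\{M:\ \theta(M)\in{\rm supp}\,\chi_1,\ E(M)\leq\epsilon't(M)\}.
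\]
Near $U$ the matrix $M$ has five simple eigenvalues $\hat\mu_k,\hat\nu_\pm$ close to $t\mu_k,t\nu_\pm$, and a separate cluster of $n-5$ eigenvalues close to zero, with sum $\hat\tau$. Therefore $E^2$ and
\[
f(M)=\sum_ka_k(\theta)\big(\hat\mu_k-t\mu_k(\theta)\big)+\delta\sum_\pm\big(\hat\nu_\pm-t\nu_\pm(\theta)\big)+\hat\tau
\]
are smooth there, where $t=t(M)$ and $\theta=\theta(M)$. Clearly $f=0$ on $\cK$. When we differentiate $f$ at a point of $\cK$, the terms containing $d\theta$ and $dt$ cancel by \eqref{eq: constraints}. (If $d=2$, then $dt=0$.) So $Df(D^2w(z))$ is the coefficient matrix of $L$.

Choose a smooth $\chi_2:[0,\infty)\to[0,1]$ which equals $1$ near $0$, is supported in $[0,\epsilon')$, and satisfies $|\tau\chi_2'(\tau)|\leq\epsilon'$. Set
\[
F_s=F^0+\chi\,(f-F^0),\qquad\chi=\chi_1(\theta)\,\chi_2(E/t).
\]
On $U$ we have $|f-F^0|\leq CE$, and hence $|f-F^0||D\chi|\leq C(s)\epsilon'$. Thus almost everywhere $DF_s$ is within $C(s)\epsilon'$ of a convex combination of $DF^0$ and a conjugate of a coefficient matrix of $L$. Taking $\epsilon'$ small gives ellipticity constants independent of $s$.

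Properties (ii) and (iii) hold by construction, and (i) holds classically where $x\neq0$. If $d<2$, no $C^2$ function touches $w$ from either side at a point with $x=0$. If $d=2$, then $w$ is a $C^{1,1}$ function solving the equation almost everywhere, and hence is a viscosity solution.
\end{proof}

We may assume that $L$ is also $(\lambda,\Lambda)$-elliptic. Let $\cJ$ be the finite dimensional space spanned by the continuous functions
\begin{equation}\label{eq: J}
1,\qquad z_i,\qquad\del_iw,\qquad z_i\del_jw-z_j\del_iw,\qquad\text{and, if $d<2$,}\quad w .
\end{equation}
They are homogeneous of degrees $0,1,d-1,d,d$. They are the variations of $w$ under the symmetries of the equation $F_s=0$. Hence they solve $Lv=0$ in every $\Omega_s$, and by continuity in $\R^n\setminus Z$.

Put $q=b/(3\delta)>1/\delta$. Let $\|\cdot\|$ denote the $L^2$ norm on $(0,\pi/3)\times G/H$ for the measure $(\sin3\theta)^q\,d\theta\,dg$. The operator $\cA$ is symmetric and nonnegative on smooth compactly supported functions, with quadratic form
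\[
Q(\phi)=\delta\|\phi_\theta\|^2+\langle V(\theta)\phi,\phi\rangle .
\]
We denote its Friedrichs extension by $\cA$ as well. Since $q>1$, there are compactly supported cutoffs $\zeta_j(\theta)\nearrow1$ with $\|\zeta_j'\|\to0$. So every bounded smooth function with $Q(\phi)<\infty$ belongs to the form domain.

By \eqref{eq: sep}, an element of $\cJ$ which is independent of $y$ and homogeneous of degree $\sigma$ restricts on $\{r=1\}$ to an eigenfunction of $\cA$, with eigenvalue $\delta\sigma^2+9\sigma$. Let $\cJ_0$ be the span of these eigenfunctions. The following spectral gap is the heart of the proof.

\begin{lem}\label{lem: key}
If $\delta$ is sufficiently small, there is $\sigma_*>d$ such that $\cA\geq\delta\sigma_*^2+9\sigma_*$ on the orthogonal complement of $\cJ_0$.
\end{lem}

\begin{proof}
We count eigenvalues. First we claim that
\begin{equation}\label{eq: dim}
\dim\cJ_0=19\quad\text{if }d<2,\qquad\dim\cJ_0=18\quad\text{if }d=2 .
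\end{equation}
The functions $x_i$ and the functions $\del_{x_i}w$ span two irreducible five dimensional representations of $G$. These are distinct, because their degrees differ if $d<2$, and because $w$ is not a quadratic polynomial if $d=2$. As a $G$-module, $\mathfrak{so}(5)$ is the sum of $\mathfrak{so}(3)$ and an irreducible module of dimension seven. Since $w$ is $G$-invariant but not radial, the rotations of $\R^5$ contribute seven dimensions. Adding $1$, and $w$ if $d<2$, gives \eqref{eq: dim}.

As $\delta\to0$ and $\theta\to\pi/6$, the coefficients of $V(\theta)$ converge to those of
\[
V_*=-A(X_0^2+X_1^2)-BX_2^2,\qquad A=\tfrac32(d-1),\quad B=\tfrac34(4-d).
\]
Note that $B\geq A$. On the vectors of weight $\pm l$ for $X_2$ in the representation of $G$ of dimension $2j+1$, the operator $V_*$ acts by
\[
A\,j(j+1)+(B-A)\,l^2 .
\]
There is one $H$-fixed line among these vectors for each even $l$ with $0<l\leq j$, one for $l=0$ if $j$ is even, and none otherwise. By the Peter--Weyl theorem, the spectrum of $V_*$ on $L^2(G/H)$ is therefore as follows.
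\[
\begin{array}{c|ccccc}
(j,l)&(0,0)&(2,0)&(2,2)&(3,2)&j\geq4\\ \hline
\text{eigenvalue}&0&9(d-1)&9&9d&\geq30(d-1)\\
\text{multiplicity}&1&5&5&7&
\end{array}
\]
Because $d>\frac{10}7$, we can fix a number $\gamma$ with
\begin{equation}\label{eq: gamma}
9d<\gamma<\gamma_1:=\min\{30(d-1),\,9(2d-1)\}.
\end{equation}

Let $V_\flat=\min\{V_*,30(d-1)\}$, a bounded operator on $L^2(G/H)$, and fix $\vartheta\in(0,1)$. For $\delta$ small and $\theta$ near $\pi/6$ we have $V(\theta)\geq(1-\vartheta)V_*$, and $V(\theta)\geq0$ for all $\theta$. Hence there is $K=K(\vartheta)$ such that, for all small $\delta$,
\begin{equation}\label{eq: Vlower}
V(\theta)\geq(1-\vartheta)V_\flat-K\cos^23\theta,\qquad0<\theta<\pi/3 .
\end{equation}
The last term is harmless because the weight concentrates at $\pi/6$. Indeed, multiply the identity
\[
\del_\theta\big((\sin3\theta)^{q+1}\cos3\theta\big)=\big(3(q+1)\cos^23\theta-3\sin^23\theta\big)(\sin3\theta)^q
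\]
by $\phi^2$, where $\phi$ has compact support, and integrate by parts. The Cauchy--Schwarz inequality gives
\[
2(q+1)\|\phi\cos3\theta\|^2\leq3\|\phi\|^2+\frac{\|\phi_\theta\|^2}{q+1} .
\]
Thus $\|\phi\cos3\theta\|^2\leq2\delta\big(\|\phi\|^2+\delta\|\phi_\theta\|^2\big)$. Together with \eqref{eq: Vlower} this shows that, for $\delta$ small,
\begin{equation}\label{eq: Qlower}
Q(\phi)\geq(1-\vartheta)Q_\flat(\phi)-\vartheta\|\phi\|^2,\qquad Q_\flat(\phi):=\delta\|\phi_\theta\|^2+\langle V_\flat\phi,\phi\rangle .
\end{equation}

The variables in $Q_\flat$ separate. The operator $-\delta\del_\theta^2-b\cot3\theta\,\del_\theta$ has a complete system of eigenfunctions, namely the Gegenbauer polynomials in $\cos3\theta$. The one of degree $i\geq0$ has eigenvalue $9\delta i^2+3bi$. So the eigenvalues of $Q_\flat$ are the sums of these numbers and the eigenvalues of $V_\flat$.

For $i=0$ we get $18$ eigenvalues which are at most $9d$, and the rest are at least $\gamma_1$. If $d=2$, then $3b=27=\gamma_1$, so all eigenvalues with $i\geq1$ are at least $\gamma_1$. If $d<2$, then $3b=9d+O(\delta)$. The terms with $i\geq1$ then give one eigenvalue $9d+O(\delta)$, and the rest are at least $9d+9(d-1)-O(\delta)$.

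In both cases, by \eqref{eq: dim}, $Q_\flat(\phi)\geq(\gamma_1-O(\delta))\|\phi\|^2$ on a subspace of codimension $\dim\cJ_0$. Choose $\vartheta$, and then $\delta$, small. By \eqref{eq: Qlower} and the min-max principle, the spectral subspace of $\cA$ for $[0,\gamma)$ has dimension at most $\dim\cJ_0$. It contains $\cJ_0$ once $\delta d^2+9d<\gamma$, and so it equals $\cJ_0$. We let $\sigma_*$ be the positive root of $\delta\sigma^2+9\sigma=\gamma$.
\end{proof}

From now on $\delta$ is fixed, and hence so are $\lambda$ and $\Lambda$. We also fix $\beta\in(d,\sigma_*)$, with $\beta<2$ if $d<2$. For an open set $W\subset\R^n$ let
\[
\cH(W)=\{v\in C(W)\cap C^\infty(W\setminus Z):\ Lv=0\text{ in }W\setminus Z\}.
\]
This is a vector space, closed under locally uniform limits. The equation $Lv=0$ is invariant under dilations and under translations in $y$. The next lemma shows that the exceptional sets $Z$ and $\{\theta\in I\}$ can be ignored.

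\begin{lem}\label{lem: remove}
We have $\cH(W)\subset S(\lambda,\Lambda)$. Conversely, if $v\in S(\lambda,\Lambda)$ in $W$, and $Lv=0$ in $W\cap\Omega_s$ for all $s>0$, then $v\in\cH(W)$.
\end{lem}

\begin{proof}
The function $\Phi=-\log(r^3\sin3\theta)$ is locally bounded below and tends to $+\infty$ at $Z$. By \eqref{eq: sep},
\[
r^2L\Phi=9\delta-27-(3b-9\delta)\cot^23\theta\leq0 .
\]
Let $v\in\cH(W)$, and suppose that $v-\phi$ has a strict local maximum at $z_0$, with $\phi\in C^2$. As $\tau\searrow0$, the function $v-\tau\Phi-\phi$ has local maxima at points $z_\tau\notin Z$ converging to $z_0$. At these points $\cM^+(D^2\phi)\geq L\phi\geq L(v-\tau\Phi)\geq0$. Hence $\cM^+(D^2\phi(z_0))\geq0$. The same argument applies to $-v$, and this proves the first claim.

For the converse, suppose that $v-\phi$ has a strict local maximum at a point $z_0\notin Z$ with $\theta(z_0)\in I$, and that $L\phi(z_0)<0$. Put $h=\theta-\theta(z_0)$ and
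\[
\phi_\tau=\phi-K\tau\sqrt{h^2+\tau^2}.
\]
Then $v-\phi_\tau$ has local maxima at points $z_\tau\to z_0$, and $D^2\phi_\tau\leq D^2\phi+O(K\tau)$. If $h(z_\tau)\neq0$, then $z_\tau$ lies in some $\Omega_s$, and $L\phi_\tau(z_\tau)<0$ is a contradiction. If $h(z_\tau)=0$, then
\[
D^2\phi_\tau(z_\tau)=D^2\phi-K\nabla h\otimes\nabla h+O(K\tau).
\]
For $K$ large and $\tau$ small this contradicts $\cM^+(D^2\phi_\tau(z_\tau))\geq0$. Arguing in the same way for $-v$, we find that $Lv=0$ in $W\setminus Z$ in the viscosity sense. The coefficients of $L$ are smooth there, and so $v$ is smooth there.
\end{proof}

\begin{lem}\label{lem: liouville}
If $v\in\cH(\R^n)$ and $|v|\leq C(1+|z|)^\beta$, then $v\in\cJ$.
\end{lem}

\begin{proof}
Suppose first that $v$ is independent of $y$. With $\tau=\log r$ we have
\begin{equation}\label{eq: ode}
\delta v_{\tau\tau}+9v_\tau=\cA v .
\end{equation}
The Caccioppoli inequality, with the cutoffs $\zeta_j$, shows that $\tau\mapsto v(\tau,\cdot)$ is locally square integrable with values in the form domain of $\cA$. So \eqref{eq: ode} may be tested against elements of the domain of $\cA$. In particular it holds for $\Pi v$, whenever $\Pi$ is the spectral projection of $\cA$ onto a bounded set. Therefore
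\[
\Pi v=e^{\tau\sigma_+(\cA)}\phi_++e^{\tau\sigma_-(\cA)}\phi_- ,
\]
where $\phi_\pm$ lie in the range of $\Pi$, and $\sigma_+(\xi)\geq0$ and $\sigma_-(\xi)\leq-9/\delta$ are the roots of $\delta\sigma^2+9\sigma=\xi$. Since $v$ is bounded as $\tau\to-\infty$, we have $\phi_-=0$. If the range of $\Pi$ is orthogonal to $\cJ_0$, then $\sigma_+(\cA)\geq\sigma_*>\beta$ on it by Lemma~\ref{lem: key}, and the growth bound gives $\phi_+=0$. Hence $v\in\cJ$.

Now let $n>5$, so that $d<\beta<2$. Difference quotients in $y$ of elements of $\cH$ lie in $\cH$, and so they satisfy the interior H\"older estimate by Lemma~\ref{lem: remove}. Iterating this estimate as in \cite[Section 5.3]{CC}, we find that $D_y^jv\in\cH(\R^n)$ and
\[
\|D_y^jv\|_{L^\infty(B_R)}\leq CR^{\beta-j},\qquad R\geq1 .
\]
Thus $D_y^2v=0$, and $v=v_0(x)+\sum y_jv_j(x)$ with $v_0,v_j\in\cH(\R^n)$. By the first part, $v_0,v_j\in\cJ$. For $j\geq1$ the function $v_j$ grows sublinearly, so it is a combination of $1$ and the $\del_{x_i}w$. Finally, $y_j\del_{x_i}w=y_j\del_{x_i}w-x_i\del_{y_j}w$ belongs to $\cJ$.
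\end{proof}

We convert this Liouville theorem into a decay estimate by the scaling argument of Simon \cite{Si}.

\begin{lem}\label{lem: decay}
There exist $\rho\in(0,\frac14)$ and $s>0$ with the following property. If $v\in S(\lambda,\Lambda)$ and $|v|\leq1$ in $B_1$, and $Lv=0$ in $B_1\cap\Omega_s$, then
\[
\inf_{J\in\cJ}\|v-J\|_{L^\infty(B_{2\rho})}\leq\tfrac18\rho^d .
\]
\end{lem}

\begin{proof}
Write $e(v,R)=\min_{J\in\cJ}\|v-J\|_{L^\infty(B_R)}$. We claim that
\begin{equation}\label{eq: lin decay}
e(v,R)\leq CR^\beta\qquad\text{for }R\leq1,\quad v\in\cH(B_1),\quad|v|\leq1 .
\end{equation}
Otherwise there are such functions $v_j$, and radii $R_j\to0$, with $R_j^{-\beta}e(v_j,R_j)\to\infty$. After increasing $R_j$ we may assume that $R^{-\beta}e(v_j,R)\leq2R_j^{-\beta}e(v_j,R_j)$ for $R_j\leq R\leq1$. Let $J_j$ attain $e(v_j,R_j)$, and put
\[
\tilde v_j(z)=\frac{(v_j-J_j)(R_jz)}{e(v_j,R_j)} .
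\]
Then $\|\tilde v_j\|_{L^\infty(B_1)}=e(\tilde v_j,1)=1$, and $e(\tilde v_j,R)\leq2R^\beta$ for $1\leq R\leq1/R_j$. Since $\cJ$ is spanned by finitely many homogeneous functions of degree at most $d$,
\[
\|J\|_{L^\infty(B_{R'})}\leq C(R'/R)^d\|J\|_{L^\infty(B_R)}\qquad\text{for }J\in\cJ,\ R'\geq R.
\]
Apply this to the differences of the best approximations to $\tilde v_j$ on consecutive dyadic balls, and sum using $d<\beta$. We obtain $\|\tilde v_j\|_{L^\infty(B_R)}\leq CR^\beta$ for $1\leq R\leq1/(2R_j)$. By the H\"older estimate, a subsequence converges locally uniformly to some $\tilde v\in\cH(\R^n)$ with the same growth and with $e(\tilde v,1)=1$. This contradicts Lemma~\ref{lem: liouville}, and proves \eqref{eq: lin decay}.

Fix $\rho<\frac14$ with $C(2\rho)^\beta\leq\rho^d/16$. If the conclusion failed along a sequence $s\to0$, a subsequence of the corresponding functions would converge locally uniformly in $B_1$. The limit would lie in $\cH(B_1)$ by Lemma~\ref{lem: remove}, and would violate \eqref{eq: lin decay}.
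\end{proof}

We fix these values of $\rho$ and $s$. The operator in Theorem~\ref{thm: main} is $F=F_s$. In case (a), an {\em $\epsilon$-solution} will mean a continuous function satisfying \eqref{eq: approx}. In case (b) we fix $\lambda',\Lambda'$, and it will mean a solution in $B_1$ of $\widetilde F(D^2u,z)=0$, for some continuous $(\lambda',\Lambda')$-elliptic $\widetilde F$ satisfying \eqref{eq: close}. In both cases, for small $\epsilon$, the $\epsilon$-solutions satisfy Pucci inequalities with fixed constants and bounded right hand sides. Hence a bounded sequence of $\epsilon_j$-solutions with $\epsilon_j\to0$ has a subsequence converging locally uniformly to a solution of \eqref{eq: main}.

\begin{prop}\label{prop: step}
There exist $C_0,\eta_0>0$ such that, for every $\eta\in(0,\eta_0]$, there is $\epsilon>0$ with the following property. If $u$ is an $\epsilon$-solution and $\|u-w\|_{L^\infty(B_1)}\leq\eta$, then
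\[
\|u-\tilde w\|_{L^\infty(B_{2\rho})}\leq\tfrac12\eta\rho^d
\]
for some function of the form
\begin{equation}\label{eq: copy}
\tilde w(z)=\ell(z)+t\,w\big(O(z-z')\big),\qquad|z'|\leq C_0\eta,\quad|t-1|\leq C_0\eta .
\end{equation}
Here $\ell$ is affine, $O\in O(n)$, and $t=1$ if $d=2$.
\end{prop}

\begin{proof}
Choose $C_0$ so that every $J\in\cJ$ with $\|J\|_{L^\infty(B_{2\rho})}\leq2$ can be written as
\begin{equation}\label{eq: Jform}
J=\ell-p\cdot\nabla w+(Tz)\cdot\nabla w+cw,\qquad|p|,|c|\leq C_0,
\end{equation}
with $\ell$ affine, $T$ skew symmetric, and $c=0$ if $d=2$.

We first claim that for small $\eta$ the conclusion holds for exact solutions of \eqref{eq: main}, with $\frac14$ in place of $\frac12$. Suppose that it fails for solutions $u_j$ and numbers $\eta_j\to0$. The functions $v_j=(u_j-w)/\eta_j$ are bounded by $1$ and lie in $S(\lambda,\Lambda)$. So a subsequence converges locally uniformly to some $v\in S(\lambda,\Lambda)$.

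If $v-\phi$ has a strict local maximum at $z_0\in\Omega_s$, then $F(D^2w+\eta_jD^2\phi)\geq0$ at points converging to $z_0$. Dividing by $\eta_j$ and using Lemma~\ref{lem: F}, we get $L\phi(z_0)\geq0$. Minima are treated in the same way, and so $Lv=0$ in $B_1\cap\Omega_s$. Lemma~\ref{lem: decay} now gives a function $J$ of the form \eqref{eq: Jform} with $\|v-J\|_{L^\infty(B_{2\rho})}\leq\rho^d/8$. Set
\[
\tilde w_j(z)=\eta_j\ell(z)+(1+\eta_jc)\,w\big(e^{\eta_jT}(z-\eta_jp)\big).
\]
Since $w\in C^1(\R^n)$, we have $(\tilde w_j-w)/\eta_j\to J$ uniformly in $B_1$. Therefore $\|u_j-\tilde w_j\|_{L^\infty(B_{2\rho})}\leq\frac14\eta_j\rho^d$ for large $j$. This contradiction proves the claim and determines $\eta_0$.

Now fix $\eta\leq\eta_0$. By compactness, if $\epsilon$ is small, then $u$ is within $\frac14\eta\rho^d$ on $B_{1/2}$ of an exact solution $\bar u$ with $\|\bar u-w\|_{L^\infty(B_1)}\leq\eta$. We conclude by applying the claim to $\bar u$.
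\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $c_*>0$ be the distance in $L^\infty(B_{1/2})$ from $w$ to the polynomials of degree at most two. Choose $\eta\leq\min\{\eta_0,c_*/2\}$ with $C_0\eta\leq\rho/8$. In case (a) we also require
\begin{equation}\label{eq: eta}
1-C_0\eta\geq\max\{\rho^{2-d},\rho^\kappa\},\qquad1+C_0\eta\leq\rho^{-\kappa}.
\end{equation}
Let $\epsilon$ be given by Proposition~\ref{prop: step}. By the global modulus of continuity \cite[Proposition 4.14]{CC} and uniqueness for the Dirichlet problem, $\epsilon$-solutions with $|u-w|\leq\epsilon$ on $\del B_1$ converge uniformly to $w$ as $\epsilon\to0$. So after decreasing $\epsilon$ we may assume that $\|u-w\|_{L^\infty(B_1)}\leq\eta$.

Apply Proposition~\ref{prop: step} and, in the notation of \eqref{eq: copy}, set
\[
u_1(z)=\frac{(u-\ell)(z'+\rho\,O^{-1}z)}{t\rho^d}.
\]
Since $|z'|\leq\rho$ and $t\geq\frac12$, we have $\|u_1-w\|_{L^\infty(B_1)}\leq\eta$. The change of variables conjugates the Hessian by $O$ and multiplies it by $\rho^{2-d}/t$. In case (b) this factor is $1$. In case (a) it is at most $1$ by \eqref{eq: eta}, and $F$ is homogeneous. As $F$ is a Hessian operator, $u_1$ is again an $\epsilon$-solution in both cases.

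We can therefore iterate. We obtain $\epsilon$-solutions
\[
u_k(z)=\frac{(u-\ell_k)(z^{(k)}+\rho^kO_k^{-1}z)}{t_k\rho^{kd}},\qquad\|u_k-w\|_{L^\infty(B_1)}\leq\eta,
\]
with $z^{(0)}=0$ and $|z^{(k+1)}-z^{(k)}|\leq C_0\eta\rho^k$. Moreover $\rho^{k\kappa}\leq t_k\leq\rho^{-k\kappa}$ in case (a), and $t_k=1$ in case (b). The centers converge to a point $z_*$ with $|z_*-z^{(k)}|\leq\rho^{k+1}/4$. It follows that
\[
\begin{aligned}
\inf_{\deg P\leq2}\|u-P\|_{L^\infty(B_{\rho^k}(z_*))}&\geq\tfrac12c_*t_k\rho^{kd},\\
\|u-\ell_k\|_{L^\infty(B_{\rho^k/2}(z_*))}&\leq2t_k\rho^{kd}
\end{aligned}
\]
for all $k\geq1$ and all $k\geq0$ respectively. These inequalities give \eqref{eq: concl a} and \eqref{eq: concl b}.

It remains to prove the last assertion of (b). We use Savin's theorem \cite{S} in the following form. There is $c_2>0$, depending on $\lambda',\Lambda',K_0$, with this property: if $\Psi$ is $(\lambda',\Lambda')$-elliptic, $\Psi(0)=0$, and $\Psi$ is $C^2$ with $|D^2\Psi|\leq K_0$ on $\{|M|\leq1\}$, then any solution of $\Psi(D^2v)=0$ with $|v|\leq c_2R^2$ in $B_R$ is $C^2$ in $B_{R/2}$, with $|D^2v|\leq1$ there.

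Let $\rho/4\leq|z_0|\leq3/4$. We have $|D^2w(z_0)|^2\leq110$ and $|\widetilde F(O_k^{-1}D^2w(z_0)O_k)|\leq\epsilon$. So we can add a multiple of $|z-z_0|^2$ of size $O(\epsilon)$ to the second order Taylor polynomial of $w$ at $z_0$, to get a polynomial $P$ solving the same equation as $u_k$. For $R\leq\rho/8$ we have
\[
|u_k-P|\leq\eta+CR^3+C\epsilon R^2\qquad\text{in }B_R(z_0).
\]
This is at most $c_2R^2$ if $R$, then $\eta$, and then $\epsilon$ were chosen small enough. Savin's theorem, applied to $u_k-P$, shows that $u_k$ is $C^2$ near $z_0$, with Hessian bounded independently of $k$. Scaling back, $u$ is $C^2$ with bounded Hessian in $B_{1/2}(z_*)\setminus\{z_*\}$. Hence it is $C^{1,1}$ in $B_{1/2}(z_*)$.
\end{proof}

\section{Applications and Extensions}

Since Theorem~\ref{thm: main} allows rough perturbations, it transfers the singularity to any class of operators which is dense in the uniform topology. We first apply this to Isaacs equations with finitely many controls.

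\begin{thm}\label{thm: isaacs}
Let $n\geq5$ and $\frac37<\alpha\leq1$. There exist finitely many positive definite matrices $A_{ij}$, and a nonempty open set of boundary data in $C(\del B_1)$, for which the solution of
\[
\min_i\max_j\Tr(A_{ij}D^2u)=0\qquad\text{in }B_1
\]
does not belong to $C^{1,\alpha}(B_{1/2})$. The same is true for all matrices sufficiently close to the $A_{ij}$.
\end{thm}

\begin{proof}
Choose $d>\frac{10}7$ and $\kappa>0$ with $d+\kappa<1+\alpha$, and take $F,\epsilon$ from Theorem~\ref{thm: main}(a). By homogeneity it suffices to approximate $F$ within $\epsilon/2$ on $\{|M|=1\}$ by an operator of the stated form. For $|N|=1$ let
\[
h_N(M)=\max\{\Tr(AM):\ \lambda I\leq A\leq\Lambda I,\ \Tr(AN)\leq F(N)\}.
\]
The set of such $A$ is nonempty because $F(N)\geq\cM^-(N)$. By the minimax theorem and the ellipticity of $F$,
\[
h_N(M)=\inf_{t\geq0}\big(\cM^+(M-tN)+F(tN)\big)\geq F(M).
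\]
Also $h_N(N)\leq F(N)$, and the $h_N$ are uniformly Lipschitz. So $\min_ih_{N_i}$ is close to $F$ on the unit sphere when $\{N_i\}$ is a fine finite net. Finally, each $h_{N_i}$ is approximated by the maximum over a finite subset of the matrices defining it.
\end{proof}

Our second application addresses the question of how far the Evans--Krylov theorem can be extended. Let $\cE_n(\lambda,\Lambda)$ be the space of all $(\lambda,\Lambda)$-elliptic operators on $S^{n\times n}$, with the topology of locally uniform convergence.

\begin{thm}\label{thm: dense}
There is an absolute constant $K_*$ such that the following holds for $n\geq5$ and $\Lambda/\lambda>K_*$. The set of $F\in\cE_n(\lambda,\Lambda)$ for which \eqref{eq: main} has a viscosity solution that is not $C^2$ contains an open and dense subset of $\cE_n(\lambda,\Lambda)$.
\end{thm}

\begin{proof}
Let $F_*$ be the operator of Theorem~\ref{thm: main}(b), and let $K_*$ be the ratio of its ellipticity constants. Multiplying $F_*$ by a constant, we may assume that these constants lie in $(\lambda,\Lambda)$. Let $\epsilon\leq1$ be given by Theorem~\ref{thm: main}(b) for $(\lambda',\Lambda')=(\lambda,\Lambda)$.

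We will insert a small copy of $F_*$ into a given $F\in\cE_n(\lambda,\Lambda)$. Put $c=(\lambda+\Lambda)/2$. Replacing $F$ by $(1-\vartheta)F+\vartheta c\Tr$ with $\vartheta$ small, we may assume that its ellipticity constants also lie in $(\lambda,\Lambda)$. Choose $M_0$ with $F(M_0)=0$. Let $M'$ and $M''$ denote the diagonal blocks of $M-M_0$ corresponding to $x$ and $y$. For $h>0$ set
\[
G_h(M)=hF_*(M'/h)+c\Tr M'',\qquad F_h=F+\chi\Big(\frac{|M-M_0|}h\Big)(G_h-F).
\]
Here $\chi:[0,\infty)\to[0,1]$ is a compactly supported cutoff, independent of $h$, which equals $1$ on $[0,1/\epsilon]$ and has $\sup|\tau\chi'(\tau)|$ small. We have $|G_h-F|\leq C(h+|M-M_0|)$. Hence, almost everywhere, $DF_h$ differs from a convex combination of $DF$ and $DG_h$ by at most $C\sup|\tau\chi'|$. So $F_h\in\cE_n(\lambda,\Lambda)$, and $F_h\to F$ uniformly as $h\to0$.

Now let $\widetilde F\in\cE_n(\lambda,\Lambda)$ satisfy $|\widetilde F-F_h|<\epsilon h$ on $\{|M-M_0|\leq h/\epsilon\}$. This condition defines an open neighborhood of $F_h$. The operator
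\[
N\mapsto h^{-1}\widetilde F\big(M_0+h(N\oplus0)\big),\qquad N\in S^{5\times5},
\]
is $(\lambda,\Lambda)$-elliptic, and is within $\epsilon$ of $F_*$ for $|N|\leq1/\epsilon$. By Theorem~\ref{thm: main}(b), the solution $u$ of its Dirichlet problem with boundary values $w_2$ is not $C^2$. Then $\frac12z^TM_0z+hu(x)$ is a viscosity solution of $\widetilde F=0$ in $B_1\subset\R^n$ which is not $C^2$.
\end{proof}

In this range, therefore, any structural hypothesis that guarantees $C^2$ regularity of viscosity solutions defines a nowhere dense class of operators. Some lower bound on $\Lambda/\lambda$ is necessary, by the Cordes--Nirenberg estimates.

We close with two limitations of the method. The threshold $d>\frac{10}7$ enters through \eqref{eq: gamma}, and we do not claim that it is optimal. The construction also relies on the action of $SO(3)$ on $\R^5$, so it does not decide whether stable singularities exist in dimensions three and four.

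\end{document}
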